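\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\N}{\mathbb N}
\newcommand{\D}{\mathbb D}
\newcommand{\K}{\mathbb K}
\newcommand{\RS}{\mathfrak R}
\newcommand{\z}{{\boldsymbol z}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dist}{\operatorname{dist}}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{condition}[theorem]{Condition}

\begin{document}

\title[Hermite-Pad\'e approximants and natural boundaries]{Hermite-Pad\'e approximants for Cauchy transforms with overlapping supports and natural boundaries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Hermite-Pad\'e approximants interpolate several power series at infinity by rational functions that share one denominator. For Cauchy transforms with overlapping supports, their behavior is expected to be governed by the analytic continuation of the weights. The known results require this continuation to be unobstructed or to have a special real structure. We treat the case in which it stops at a natural boundary. The number of functions and the mutual position of the supports are arbitrary, and the weights are polynomials in the branches of a function holomorphic on a given finitely sheeted Riemann surface with boundary. For almost every such function we obtain the $n$-th root asymptotics and the limit zero distribution of Hermite-Pad\'e polynomials of both types, along every interior ray of multi-indices. The limit is not random. It is the unique solution of a free boundary problem, which takes the place of Nuttall's Riemann surface. The proof rests on a local analog of the subspace theorem that remains valid across the natural boundary of a Gaussian analytic function.
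\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $f_1,\ldots,f_p$ be holomorphic germs vanishing at infinity, $\vec n=(n_1,\ldots,n_p)\in\N^p$, and $|\vec n|=n_1+\cdots+n_p$. Hermite-Pad\'e polynomials of \emph{type II} are polynomials $Q_{\vec n}\not\equiv0$ and $P^{(j)}_{\vec n}$ such that
\begin{equation}\label{II}
\deg Q_{\vec n}\le|\vec n|,\qquad R^{(j)}_{\vec n}:=Q_{\vec n}f_j-P^{(j)}_{\vec n}=\mathcal O\big(z^{-n_j-1}\big),\quad 1\le j\le p,
\end{equation}
as $z\to\infty$. The quotients $P^{(j)}_{\vec n}/Q_{\vec n}$ are the \emph{Hermite-Pad\'e approximants}. Polynomials of \emph{type I} are polynomials $A^{(0)}_{\vec n},\ldots,A^{(p)}_{\vec n}$, not all zero, such that
\begin{equation}\label{I}
\deg A^{(j)}_{\vec n}<n_j\ \ (j\ge1),\qquad L_{\vec n}:=\sum_{j=1}^pA^{(j)}_{\vec n}f_j-A^{(0)}_{\vec n}=\mathcal O\big(z^{-|\vec n|}\big).
\end{equation}
Both exist by linear algebra. Neither need be unique, and our results apply to any choice.

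For $p=1$ the $n$-th root asymptotics is given by Stahl's theorem \cite{St97}, provided that the germ continues along all paths avoiding a compact set of capacity zero (see \cite{Kom} for a repair of the first step of its proof). For $p>1$, Nuttall \cite{Nut} predicted that the asymptotics is encoded in a compact Riemann surface with $p+1$ sheets. Asymptotic results are known in two kinds of situations. In the first, the $f_j$ are Cauchy transforms of positive measures on the real line that form an Angelesco, Nikishin, or generalized Nikishin system, and positivity leads to a vector equilibrium problem \cite{GR,Nik,GRS,AL,Rakh11}. In the second, the functions have few singularities, arranged so that the surface or the corresponding symmetric contours can be found \cite{AKV,RS,KPSC,Rakh18}.

Overlapping supports belong to the second kind even when the measures are positive, as Stahl discovered \cite{St87}. Aptekarev, Van Assche, and Yattselev \cite{AVY} obtained strong asymptotics for two holomorphic weights $\rho_1,\rho_2$ on $[-1,a]$ and $[-a,1]$. They had to assume that $\rho_2/\rho_1$ continues to a large domain determined by $a$, and for some $a$ that it is constant \cite[Condition~7]{AVY}. Referring to a conjecture in \cite{Ap08}, they explain that the correct surface must depend on the continuation of this ratio. This leaves open what happens when the ratio cannot be continued that far. That situation is the typical one, since a typical function holomorphic in a domain has its boundary as a natural boundary.

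In this paper we determine the $n$-th root asymptotics in the typical situation, for any number of functions and any position of the supports. We fix the domain of holomorphy, which may have several sheets, and choose a holomorphic function on it at random. With probability one, the polynomials \eqref{II} and \eqref{I}, their remainders, and all continuations of the remainders have $n$-th root asymptotics. The limit does not depend on the chosen function. In this sense the dependence conjectured in \cite{Ap08} holds, and the domain of continuation is all that matters. The same theorem covers almost every $p$-tuple of functions holomorphic on a given finitely sheeted surface with boundary. The earlier work on random functions that we know of concerns Pad\'e approximants to power series in a disk, see \cite{DV}.

The words ``almost every'' cannot be dropped. The series $\sum z^{-k!}$ has the unit circle as its natural boundary, but $Q_n=z^n$ is a Pad\'e denominator for $n=k!$, $k\ge2$. We make no claim about strong asymptotics or about surfaces with infinitely many sheets.

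In Section~\ref{sec:RS} we describe the approximated functions, and in Section~\ref{sec:FB} the problem that replaces Nuttall's surface. The main theorem and two explicit cases are stated in Section~\ref{sec:HP}. Section~\ref{sec:LF} contains the local theorem behind these results. The proofs occupy Sections~\ref{sec:geom}--\ref{sec:global}.

\section{Riemann Surface and Weights}\label{sec:RS}

Let $\RS$ be a compact Riemann surface, not necessarily connected, and let $\pi:\RS\to\overline\C$ be a holomorphic map of degree $d$ that is non-constant on each component. Let $O\subset\RS$ be an open set with finitely many components that meets every component of $\RS$. Put
\[
X:=\RS\setminus\overline O .
\]
For instance, $X$ can be any finite disjoint union of Jordan domains. No smoothness of $\partial X$ is assumed.

Let $\mathcal H$ be a Hilbert space of holomorphic functions on $X$, with continuous point evaluations, that contains all functions holomorphic near $\overline X$. The Bergman space of $X$ for a smooth area form on $\RS$ is an example. Given an orthonormal basis $\{t_k\}$, set
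\begin{equation}\label{gaf}
t:=\sum\nolimits_k\zeta_kt_k,
\end{equation}
where the $\zeta_k$ are independent standard Gaussian variables, either all complex or all real. The series converges locally uniformly with probability one. ``Almost every $t$'' refers to the distribution of \eqref{gaf}.

Let $F_1,\ldots,F_p\subset\C$ be oriented piecewise analytic Jordan arcs or curves. They may cross, overlap, or coincide. For each $j$, fix finitely many continuous lifts $\z_{j1},\z_{j2},\ldots:F_j\to X$ and a polynomial $\mathsf r_j$ with complex coefficients. Define
\begin{equation}\label{f}
\rho_j(x):=\mathsf r_j\big(t(\z_{j1}(x)),t(\z_{j2}(x)),\ldots\big),\qquad f_j(z):=\frac1{2\pi\mathrm i}\int_{F_j}\frac{\rho_j(x)}{x-z}\,\mathrm dx .
\end{equation}
We use the second formula, and the resulting $R^{(j)}_{\vec n}$ and $L_{\vec n}$, in every component of $\C\setminus F$, where $F:=\bigcup F_j$. The following is assumed throughout.

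\begin{condition}\label{cond}
For at least one function $t$ holomorphic on $X$, the germs of $f_1,\ldots,f_p$ at infinity are linearly independent over $\C$.
\end{condition}

Two cases are of particular interest.
\begin{itemize}
\item[(A)] $F_1\ne F_2$ are real intervals, and $X$ is the disjoint union of two Jordan domains $D_0$ and $D$, each containing $F_1\cup F_2$. We take $\rho_1=t|_{D_0}$ and $\rho_2/\rho_1=t|_D$. This is the setting of \cite{AVY} without symmetry and without any restriction on the size of $D$. With real $\zeta_k$ and a basis that is real on the intervals, it includes positive weights.
\item[(B)] $X$ consists of $p$ surfaces, each with a marked unramified point over infinity. The curve $F_j$ is a large clockwise circle, lifted around the $j$-th marked point, and $\rho_j=t$. Up to additive constants, the germs $f_j$ are then the germs of $t$ at the marked points.
\end{itemize}

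\section{Free Boundary Problem}\label{sec:FB}

The limit object records the exponential size of every linear combination of the polynomials and remainders. We first fix the language for it.

A \emph{filtration} of an $m$-dimensional vector space $V$ is a function $u:V\to[-\infty,\infty)$ with $u(0)=-\infty$ and $u(av+bv')\le\max\{u(v),u(v')\}$ for all scalars $a,b$. Its sublevel sets form a chain of subspaces. A basis $\{v_i\}$ \emph{splits} $u$ if
\[
u\Big(\sum a_iv_i\Big)=\max\{u(v_i):a_i\ne0\}.
\]
Splitting bases exist, and this formula also extends $u$ to any larger field of scalars. The values $\lambda_1\le\cdots\le\lambda_m$ of $u$ on a splitting basis are its \emph{exponents}, and $\tr u:=\sum\lambda_i$. We write $\tr(u|W)$ for the trace of the restriction to a subspace $W$. If $\tr u>-\infty$, we call $u$ \emph{finite}. For finite filtrations we put $\|u-u'\|:=\sup_{v\ne0}|u(v)-u'(v)|$.

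Let $\Bbbk\subset\C$ be the countable field generated by the coefficients of the $\mathsf r_j$. Let $\Sigma\subset\C$ be a finite set containing the finite critical values of $\pi$ and such that, near each point of $F\setminus\Sigma$, the set $F$ is one analytic arc which every $F_j$ either contains or misses. Attach an indeterminate $T_\z$ to each point $\z\in X$. For $z\in\C\setminus\Sigma$ put
\begin{equation}\label{K}
\K_z:=\Bbbk\big(T_\z:\ \z\in X,\ \pi(\z)=z\big).
\end{equation}
Indeterminates on the same local sheet are identified. Since $X$ is open, $\K_z\subseteq\K_{z'}$ for $z'$ near $z$. The inclusion can be strict when $z\in\pi(\partial X)$.

Let $m=p+1$ and let $V_z$ be the $\K_z$-space with basis $e_0,\ldots,e_p$. For $z\in F\setminus\Sigma$ this space has two bases, one for each side of $F$. They are related by
\begin{equation}\label{jump}
e_j^+=e_j^-+\mathsf r_j\big(T_{\z_{j1}(z)},T_{\z_{j2}(z)},\ldots\big)e_0\qquad\text{if } z\in F_j,
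\end{equation}
where $+$ is the left side of $F_j$. The other basis vectors agree. Thus every $v\in V_z$ can be regarded as a vector of $V_{z'}$ for $z'$ near $z$. If a filtration $\xi_z$ is given on each $V_z$, then $\xi(v)$ is a function defined near $z$. A family of finite filtrations is \emph{continuous} if $\|\xi_{z'}-\xi_z\|\to0$ as $z'\to z$, the norm being taken on $V_{z'}$.

\begin{theorem}\label{thm:FB}
Let $c_1,\ldots,c_p>0$ and $\sum c_j=1$. There is exactly one continuous family $\xi_z$, $z\in\C\setminus\Sigma$, such that
\begin{itemize}
\item[(a)] for every $z$ and every subspace $W\subseteq V_z$, the function $\tr(\xi|W)$ is subharmonic near $z$;
\item[(b)] $\tr\xi\equiv0$, and the exponents are bounded on bounded sets;
\item[(c)] $\xi(e_0)\le\log|z|+\mathcal O(1)$ and $\xi(e_j)\le-c_j\log|z|+\mathcal O(1)$, $1\le j\le p$, as $z\to\infty$.
\end{itemize}
\end{theorem}

The exponents of $\xi$ play the role of the ordered branches of the harmonic function on Nuttall's surface. Each sum $\lambda_{k+1}+\cdots+\lambda_m$ is subharmonic, and it is harmonic where $\lambda_k<\lambda_{k+1}$. So these sums solve an equilibrium problem of Nikishin type whose plates $\{\lambda_k=\lambda_{k+1}\}$ are not known in advance. For $p=1$, consider an arc of the plate, away from $\pi(\partial X)$, across which the sublevel line changes. There (a) says that the two normal derivatives of $\lambda_2$ are equal, which is Stahl's symmetry property. The natural boundary acts as an obstacle: by continuity, a sublevel subspace that involves $T_\z$ must disappear by the time $\z$ reaches $\partial X$.

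Filtrations are points of a Euclidean building, and (a) says that Busemann functions are subharmonic along $\xi$. This viewpoint comes from the theory of harmonic maps to buildings \cite{GS} and its use in WKB analysis \cite{KNPS}. We need no results from that theory.

Uniqueness in Theorem~\ref{thm:FB} is proved in Section~\ref{sec:geom} and existence in Section~\ref{sec:global}.

\section{Asymptotics of Hermite-Pad\'e Approximants}\label{sec:HP}

A superscript $t$ denotes the substitution $T_\z=t(\z)$. For $v=\sum v_je_j\in V_z$, and for $v'=\sum v_j'e_j^\vee$ in the dual space $V_z^\vee$, put
\[
\mathcal R_{\vec n}[v]:=v_0^tQ_{\vec n}+\sum_{j\ge1}v_j^tR^{(j)}_{\vec n},\qquad
\mathcal L_{\vec n}[v']:=(v_0')^tL_{\vec n}-\sum_{j\ge1}(v_j')^tA^{(j)}_{\vec n}.
\]
By \eqref{jump} and the Plemelj formula, these functions are meromorphic near $z$ even when $z\in F$. Let $\xi^\vee$ be the dual filtration, which is split by the dual of a splitting basis $\{v_i\}$ of $\xi$ and satisfies $\xi^\vee(v_i^\vee)=-\xi(v_i)$. We normalize the polynomials so that $|Q_{\vec n}|$ and $\max_{j\ge1}|A^{(j)}_{\vec n}|$ have maximum $1$ on the unit circle.

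\begin{theorem}\label{thm:main}
For almost every $t$ the following holds. Let $|\vec n|\to\infty$ so that $n_j/|\vec n|\to c_j>0$, and let $\xi$ be given by Theorem~\ref{thm:FB}. Then, for all $z\in\C\setminus\Sigma$ and all non-zero $v\in V_z$, $v'\in V_z^\vee$,
\begin{equation}\label{main}
\frac1{|\vec n|}\log\big|\mathcal R_{\vec n}[v]\big|\to\xi(v)-\kappa,\qquad
\frac1{|\vec n|}\log\big|\mathcal L_{\vec n}[v']\big|\to\xi^\vee(v')-\kappa'
\end{equation}
in $L^1$ near $z$, where $\kappa=\max_{|z|=1}\xi(e_0)$ and $\kappa'=\max_{j\ge1}\max_{|z|=1}\xi^\vee(e_j^\vee)$. In particular:
\begin{itemize}
\item[(i)] the zero counting measures of $Q_{\vec n}$, divided by $|\vec n|$, converge weakly to the compactly supported probability measure $\mu:=\frac1{2\pi}\Delta\xi(e_0)$;
\item[(ii)] those of $A^{(j)}_{\vec n}$, $j\ge1$, converge to the measure $\frac1{2\pi}\Delta\xi^\vee(e_j^\vee)$ of mass $c_j$;
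\item[(iii)] in planar measure on compact subsets of $\C\setminus F$,
\[
\big|f_j-P^{(j)}_{\vec n}/Q_{\vec n}\big|^{1/|\vec n|}\to\exp\{\xi(e_j)-\xi(e_0)\}.
\]
\end{itemize}
\end{theorem}

Hence the $j$-th approximant converges in measure where $\xi(e_j)<\xi(e_0)$, a set that contains a neighborhood of infinity, and it diverges where $\xi(e_j)>\xi(e_0)$. The points of overinterpolation in $\C\setminus F$ are distributed according to $\frac1{2\pi}\Delta\xi(e_j)$. None of these objects depends on $t$ or on $\mathcal H$.

In the next two propositions $p=2$, $c_1=c_2=1/2$, $X=D\subset\overline\C$ is a domain containing $[-1,1]$, $\rho_1=1$, and $\rho_2=t$. The first shows that an arbitrarily rough boundary can attract the points of overinterpolation, so that no algebraic curve can describe the limit.

\begin{proposition}\label{prop:nik}
Let $F_1=F_2=[-1,1]$, and let $D$ be a bounded Jordan domain symmetric in the real line. Denote by $\mathsf b_F$ and $\mathsf b_{\partial D}$ the balayage onto $F$ and $\partial D$, and by $\omega$ the arcsine distribution. Then
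\[
\mu=\frac34\sum_{k\ge0}4^{-k}(\mathsf b_F\mathsf b_{\partial D})^k\omega .
\]
Both approximants converge in measure in $\C\setminus F$, and the points of overinterpolation have the limit distribution $\frac12\mathsf b_{\partial D}\mu$.
\end{proposition}

The second gives the exact range of validity of the surface of \cite{AVY} in its most explicit case.

\begin{proposition}\label{prop:sharp}
Let $F_1=[-1,a]$ and $F_2=[-a,1]$ with $a=1/\sqrt2$. Let $N_0,N_1,N_2$ be the branches of the harmonic function on the surface of \cite[Section~2]{AVY}. The exponents of $\xi$ are everywhere equal to $N_0/2,N_1/2,N_2/2$ if and only if $D$ contains $G:=\{z:\operatorname{Re}z^2<1/2\}$.
\end{proposition}

\section{Linear Forms near a Natural Boundary}\label{sec:LF}

Call a holomorphic function on $X$ \emph{free} if its germs at distinct unramified points of any fiber are algebraically independent over $\Bbbk$. Almost every $t$ is free. Indeed, $\mathcal H$ interpolates arbitrary values on finite sets, so a non-zero polynomial in finitely many values of $t$ vanishes with probability zero, and countably many polynomials and fibers suffice.

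In this section $m\geq1$ is arbitrary. Let $\Omega$ be a disk without critical values of $\pi$. Let $s_n$ be holomorphic matrices in $\Omega$, of a fixed size and with $m$ columns, such that $\sup_\Omega|s_n|\le e^{Cn}$. The index runs over any infinite subset of $\N$. For free $t$ and a column $v\in\K_z^m$ with polynomial entries, put
\begin{equation}\label{u}
u(v):=\Big(\limsup_{n}\frac1n\log|s_nv^t|\Big)^*,
\end{equation}
where $*$ is the upper semicontinuous regularization. This function is subharmonic near $z$ (we allow the constant $-\infty$) and equals the upper limit almost everywhere. It does not change when $v$ is multiplied by a non-zero polynomial. Therefore it defines a filtration $u_z$ of $\K_z^m$ for every $z\in\Omega$.

\begin{theorem}\label{thm:local}
For almost every $t$, the function $z\mapsto\tr u_z$ is subharmonic in $\Omega$ for all $m$, all disks $\Omega$, and all sequences $s_n$ as above.
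\end{theorem}

The matrices $s_n$ may depend on $t$, and $\Omega$ may meet $\pi(\partial X)$. The theorem limits how well $t$ can be approximated by functions that do continue across $\partial X$. Its arithmetic counterpart is the subspace theorem for almost every point of a manifold \cite{BdS}.

Away from $\pi(\partial X)$ the statement is deterministic and is proved in Section~\ref{sec:int}. Section~\ref{sec:bd} treats the boundary. There we imitate $\partial X$ by a function $\tau$ with many branch points just outside $X$, and prove a maximum principle for $\tau$. We then express this principle as a lower bound for a Gram determinant. The determinant is a polynomial in $t$ of degree $\mathcal O(n)$, and an error $e^{o(n^2)}$ is acceptable, so the bound passes from $\tau$ to almost every $t$. Lower bounds for random determinants are used in a similar spirit in \cite{HS}.

\section{Geometry}\label{sec:geom}

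\subsection{Filtrations}

Any two chains of subspaces have a common adapted basis, so any two filtrations have a common splitting basis. The following facts are consequences of this and of Gaussian elimination. In (F2)--(F5) the filtrations are finite.
\begin{itemize}
\item[(F1)] $\tr u=\min\sum u(v_i)$, the minimum being taken over all bases.
\item[(F2)] If $u\le u'$, then $\|u'-u\|\le\tr u'-\tr u$.
\item[(F3)] If $\{v_i\}$ splits $u$ and $a_J$ are the Pl\"ucker coordinates of $W$ in this basis, then $\tr(u|W)=\max\{\sum_{i\in J}u(v_i):a_J\ne0\}$.
\item[(F4)] The sum $\sigma_j$ of the $j$ largest exponents is the maximum of $\tr(u|W)$ over the $j$-dimensional coordinate subspaces of any fixed basis.
\item[(F5)] For $0<k=\dim W<m$, define the \emph{gap} $g_W:=(\lambda_{k+1}-\max_Wu)^+$. It equals $g_k:=\lambda_{k+1}-\lambda_k$ if $W$ is a sublevel subspace, and zero otherwise. For $v\ne0$,
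\[
u(v)=\lambda_m-\sum_{W\ni v}g_W,\qquad \tr u=m\lambda_m-\sum_W(\dim W)g_W .
\]
Exponents are $1$-Lipschitz and gaps are $2$-Lipschitz functions of $u$.
\end{itemize}
In a continuous family, therefore, the $k$-dimensional sublevel subspace is locally constant on $\{g_k>0\}$. We say that a subspace \emph{involves} an indeterminate if its reduced echelon basis does.

\begin{lemma}\label{lem:cont}
If all functions $u(v)$ are upper semicontinuous and $\tr u$ is finite and continuous, then the family $u$ is continuous.
\end{lemma}
\begin{proof}
Upper semicontinuity on a splitting basis of $u_z$ gives $u_{z'}\le u_z+o(1)$ as $z'\to z$. Now apply (F2).
\end{proof}

\subsection{Uniqueness}

\begin{lemma}\label{lem:max}
If two continuous families $u,u'$ satisfy {\rm(a)}, then $\tr\max\{u,u'\}$ is subharmonic.
\end{lemma}
\begin{proof}
The function is continuous. Fix $z_0$ and a common splitting basis $\{v_i\}$ at $z_0$. Let $I=\{i:u_{z_0}(v_i)\ge u'_{z_0}(v_i)\}$, and let $V_J$ be the span of $\{v_i\}_{i\in J}$. For $|J|=|I|$ put $\Theta_J=\tr(u|V_J)+\tr(u'|V_{J^c})$. At $z_0$ we have $\Theta_I=\tr\max\{u,u'\}$ and $\Theta_I>\Theta_J$ for $J\ne I$. The strict inequalities persist near $z_0$. Since $\Theta_I$ is subharmonic, it is enough to show that $\Theta_I\le\tr\max\{u,u'\}$ there.

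Take a common splitting basis $\{v_i'\}$ at a nearby point, and let $a_{JL}$ be the minors of the matrix that expresses $\{v_i\}$ through $\{v_i'\}$. By (F3),
\[
\Theta_I=\sum\nolimits_{i\in L}u(v_i')+\sum\nolimits_{i\in L'}u'(v_i')
\]
for some $L,L'$ with $a_{IL}a_{I^cL'}\ne0$. If $L$ met $L'$, the Laplace expansion $\sum_J\pm a_{JL}a_{J^cL'}=0$ would give $J\ne I$ with $a_{JL}a_{J^cL'}\ne0$, and then $\Theta_J\ge\Theta_I$. So $L'=L^c$, and the required inequality follows.
\end{proof}

Let $\xi,\xi'$ both satisfy (a)--(c). By (F2), near infinity each of them is at bounded distance from the filtration split by $\{e_j\}$ with values $\log|z|$ and $-c_j\log|z|$. By Lemma~\ref{lem:max} and the removability of $\Sigma$, the function
\[
\Psi_{\theta,x}:=\tr\max\{\theta\xi,\xi'+x\},\qquad \theta>0,\quad x\in\mathbb R,
\]
is subharmonic in $\C$. For $\theta=1$ it is bounded, hence constant. In a common splitting basis at $z$ we have $\Psi_{1,x}=\sum(\gamma_i+x)^+$, where $\gamma_i=\xi'(v_i)-\xi(v_i)$. Thus the multi-set $\{\gamma_i\}$ does not depend on $z$. Also $\sum\gamma_i=0$.

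Suppose that not all $\gamma_i$ vanish. Choose $x$ so that the numbers $\gamma_i+x$ are non-zero and of both signs, and let $H=\sum_{\gamma_i+x<0}\xi(v_i)$. On a bounded set, $\Psi_{\theta,x}=\Psi_{1,x}+(\theta-1)H$ for all $\theta$ close to $1$. Taking both signs of $\theta-1$, we see that $H$ is harmonic in $\C$. But $H$ is a sum of some, and not all, exponents of $\xi$. So $|H|$ is comparable to $\log|z|$ at infinity, which is impossible. Hence $\xi=\xi'$.

\subsection{Explicit Solutions}

Here we take Theorem~\ref{thm:main} and the existence of $\xi$ for granted. By (F3), property (a) holds near any point where $\xi$ is split by a fixed basis with harmonic values, even if this basis needs a larger field of scalars.

\begin{proof}[Proof of Proposition~\ref{prop:nik}]
Let $\mu$ be given by the series, $\hat\mu=\mathsf b_{\partial D}\mu$, and $U^\mu=\int\log|z-x|\,\mathrm d\mu(x)$. Put
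\[
\lambda_3=U^\mu+2\alpha,\qquad \lambda_1=-\tfrac12U^{\hat\mu}-\alpha,\qquad \lambda_2=-\lambda_1-\lambda_3 .
\]
Then $\lambda_2-\lambda_1$ is the Green potential of $\mu$ in $D$ and vanishes outside $D$. Since $2\mu=\frac32\omega+\frac12\mathsf b_F\hat\mu$, the constant $\alpha$ can be chosen so that $\lambda_3=\lambda_2$ on $F$. Off $F$ the function $\lambda_3-\lambda_2$ is superharmonic and therefore positive. Let $\xi$ take the values $\lambda_3,\lambda_2,\lambda_1$ on the splitting basis $e_0,e_1,e_2-Te_1$ in $D$, and on $e_0,e_1,e_2$ outside $D$. This family is continuous and satisfies (b) and (c).

Property (a) needs checking only on $(-1,1)$ and $\partial D$. Near $(-1,1)$ the basis $e_1^+,e_1^-,e_2-Te_1$ splits $\xi$. Its values are harmonic by the reflection principle, because $\lambda_3-\lambda_2$ is symmetric in the real line. Near $\partial D$, a proper subspace defined over $\Bbbk$ has trace $\lambda_3$, $\lambda_2$, $\lambda_2+\lambda_3$, or $-\lambda_3$, and all four are subharmonic there. Finally, $\xi(e_0)=\lambda_3$ and $\xi(e_1)=\xi(e_2)=\lambda_2$, which gives the claims.
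\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:sharp}]
We use the following facts from \cite[Theorems~1 and~3, Section~6.3]{AVY}. The branches sum to zero, $N_0=2\log|z|+\mathcal O(1)$, and $N_{1},N_2=-\log|z|+\mathcal O(1)$. The branches $N_0,N_1$ continue each other across $(-a,a)$, and $N_0,N_2$ do so across the rest of $(-1,1)$. Off $[-1,1]$ the branch $N_0$ is strictly the largest. The sign of $N_1-N_2$ is that of $1/2-\operatorname{Re}z^2$.

Suppose that $G\subset D$. Assign the values $N_0/2,N_1/2,N_2/2$ to $e_0,e_1,e_2-Te_1$ in $G$, to $e_0,e_1,e_2$ on the right of $G$, and to $e_0,e_2,e_1$ on its left. The following bases split the resulting family with harmonic values:
\begin{itemize}
\item $e_0,e_1,e_2-Te_1$ and $e_0,e_2,e_2-Te_1$ near the right and left parts of $\partial G$;
\item $e_1^+,e_1^-,e_2-Te_1$ near $(-a,a)$;
\item $e_2^+,e_2^-,e_1$ near $(a,1)$, and $e_1^+,e_1^-,e_2$ near $(-1,-a)$.
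\end{itemize}
Outside $D$ the family is defined over $\Bbbk$. So it is the solution $\xi$.

Conversely, suppose that $\xi$ has the stated exponents. Its sublevel plane is locally constant off $[-1,1]$, so by (c) it is spanned by $e_1,e_2$. On $(-a,a)$ the sublevel line lies in the planes coming from both sides, so it is spanned by $e_2-Te_1$. This line is locally constant in the connected set $G$ and involves $T$. Hence $G\subset D$.
\end{proof}

\section{Local Analysis: Interior Points}\label{sec:int}

\begin{proposition}\label{prop:int}
Let $V$ be a fixed $m$-dimensional space over a countable field. Let $u_z$ be filtrations of $V$ such that every $u(v)$ is subharmonic in a domain. Then $\tr u$ is subharmonic there.
\end{proposition}

For $m=2$ this is essentially the potential-theoretic second main theorem of Eremenko and Sodin \cite{ES,EFS}.

Let $\mathcal D$ be the vector lattice of pointwise differences of locally bounded subharmonic functions. Every point is a Lebesgue point of $\varphi\in\mathcal D$, and $\varphi$ is subharmonic if $\Delta\varphi\ge0$. For non-negative functions of this class we use three facts.
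\begin{itemize}
\item[(P1)] $\Delta\varphi\ge0$ on $\{\varphi=0\}$.
\item[(P2)] If $\varphi_1\varphi_2\equiv0$, then $\Delta\varphi_2=0$ on $\{\varphi_1>0\}$.
\item[(P3)] Let $\varphi_1,\varphi_2,\varphi_3$ have pairwise zero products, and let $\Delta\varphi_i=a_i\nu$ for a positive measure $\nu$. Then $a_1a_2a_3=0$ $\nu$-almost everywhere.
\end{itemize}
The first is Grishin's lemma, see \cite{Sod}. The second follows from $\varphi_2=(\varphi_2-\varphi_1)^+$ and the identity $\Delta\max\{a,b\}=\Delta a$ on $\{a>b\}$, valid for bounded subharmonic $a,b$ \cite{BT}. The third is a form of the theorem on three disjoint sets in \cite{EFS}. We include a proof.

\begin{proof}[Proof of {\rm(P3)}]
Suppose not. Write $B_r$ for the disk of radius $r$ about $z$. At a $\nu$-typical point $z$ with $a_1a_2a_3\ne0$ we have $|\Delta\varphi_i-a_i(z)\nu|(B_r)=o(\nu(B_r))$ and $\liminf\nu(B_r)/r^2>0$. By (P2), also $\varphi_i(z)=0$ for all $i$. By Jensen's formula, the mean of $\varphi_i$ over $\partial B_r$ is $(a_i(z)+o(1))N(r)$, where $2\pi N(r)=\int_0^r\nu(B_x)\,\mathrm dx/x$. So $a_i(z)>0$, and we may scale to $a_i(z)=1$.

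Since $\liminf N(r)/r^2>0$, there are $r_k\to0$ with $N(4r_k)\le64N(r_k)$. On $|\zeta|<2$ the functions $\varphi_i(z+r_k\zeta)/N(r_k)$ have bounded $L^1$ norms, and their Laplacians have bounded mass. Along a subsequence they converge in $L^1_{\rm loc}$ to non-zero functions $\tilde\varphi_i\ge0$ with pairwise zero products and harmonic differences. The harmonic function $\tilde\varphi_1-\tilde\varphi_2$ vanishes on $\{\tilde\varphi_3>0\}$, which has positive area. Hence $\tilde\varphi_1=\tilde\varphi_2$, so both vanish. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:int}]
Replacing $u(v)$, $v\ne0$, by $\max\{u(v),-C\}$ and passing to a decreasing limit, we may assume that the exponents are locally bounded. The case $m=1$ is trivial.

Let $m=2$. The functions $\lambda_2$ and $\lambda_2-g_W$ are subharmonic for every line $W$. By (P3), so is $2\lambda_2-\sum g_W$ when the sum runs over finitely many lines. These functions decrease to $\tr u$.

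Let $m\ge3$ and use induction. By (F4), $\sigma_1,\ldots,\sigma_{m-1}$ are subharmonic. Fix $v_0\ne0$. The formula $v\mapsto\tr(u|\langle v_0,v\rangle)$ defines a filtration of $V/\langle v_0\rangle$, namely the quotient filtration plus $u(v_0)$. Its values are subharmonic by the case $m=2$. Hence so is its trace, which is $\tr u+(m-2)u(v_0)$. It follows that all $\lambda_k$ and all $g_W$ belong to $\mathcal D$.

For a finite set $\mathcal W$ of $k$-dimensional subspaces, the functions $g_W$, $W\in\mathcal W$, and $g_k-\sum_{\mathcal W}g_W$ are non-negative with pairwise zero products. Thus (P1) and (P2) give $\sum_{\mathcal W}|\Delta g_W|\le|\Delta g_k|$. We may therefore take Laplacians in (F5) term by term, and pass to densities with respect to $\nu=\Delta\lambda_m+\sum_k|\Delta g_k|$.

Call $W$ \emph{active} at a point if $\Delta g_W$ has non-zero density there. Subspaces that are not nested have gaps with zero product. By (P3), at $\nu$-almost every point no three active subspaces are pairwise non-nested. So there are finitely many of them, and by Dilworth's theorem they form a union of two chains. Take a basis $\{v_i\}$ adapted to both chains. Each active $W$ contains exactly $\dim W$ of its vectors. By (F5), the density of $\Delta\tr u$ at this point equals that of $\sum\Delta u(v_i)$, which is non-negative.
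\end{proof}

\section{Local Analysis: Boundary Points}\label{sec:bd}

In this section we prove Theorem~\ref{thm:local}. Fix $m$ and a disk with rational center and radius. Take it so small that the concentric closed disk of four times the radius contains no critical value of $\pi$ and does not contain the projection of any component of $O$. After an affine change of variable, it is the unit disk $\D$. Let $\z_1(z),\ldots,\z_d(z)$ be the sheets of $\RS$ over $4\D$, and put
\[
E_i:=\{z:\z_i(z)\notin X\},\qquad \K:=\Bbbk(T_1,\ldots,T_d).
\]
Then $\K_z=\Bbbk(T_i:z\notin E_i)\subseteq\K$.

\subsection{Smooth Families}

In this section the letter $\xi$ denotes a \emph{smooth family}, that is,
\[
\xi_z(v)=\lambda_m(z)-\sum_{W\ni v}g_W(z),\qquad v\in\K^m\setminus\{0\}.
\]
Here $W$ runs over finitely many proper subspaces, $\lambda_m$ and $g_W\ge0$ belong to $C_0^\infty(2\D)$, and for every $z$ the subspaces with $z\in\supp g_W$ are nested and defined over $\K_z$. The exponents $\lambda_i$ are smooth. Let $\Lambda=\operatorname{diag}(\lambda_1,\ldots,\lambda_m)$.

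If $t$ is free, each $W$ specializes to a holomorphic subbundle $W^t$ of $\C^m$ near $\supp g_W$. Let $\operatorname{pr}_{W^t}$ be the orthogonal projection onto it, and put
\[
\Xi^t:=\lambda_mI-\sum\nolimits_Wg_W\operatorname{pr}_{W^t}.
\]
Near a point $z_0$, choose a holomorphic frame $\Phi=(\Phi_1,\ldots,\Phi_m)$ that is adapted to the chain of these subbundles and is unitary at $z_0$. Write $\Phi=US$ with $U$ unitary, $S$ upper triangular, and $S(z_0)=I$. Then $\Xi^t=U\Lambda U^*$. Since the $\lambda_i$ increase with $i$,
\begin{equation}\label{frame}
e^{x\Xi^t}\Phi e^{-x\Lambda}=Ue^{x\Lambda}Se^{-x\Lambda}=U\big(I+\mathcal O(|z-z_0|)\big)\quad\text{uniformly in } x\ge0 .
\end{equation}
By compactness, the size of the neighborhood and the implied constant can be taken independent of $z_0$.

Let $u$ be given by \eqref{u}, and let $\varphi$ be continuous in an open set. In that set,
\begin{equation}\label{equiv}
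u\le\xi+\varphi\ \text{ a.e.}\iff\limsup\frac1n\log\big|s_ne^{-n\Xi^t}\big|\le\varphi\ \text{ locally uniformly}.
\end{equation}
For the forward implication, note that $\Phi_i$ is a meromorphic combination of vectors $v^t$ with $\xi(v)\le\lambda_i$. Apply Hartogs' lemma to $s_n\Phi_i$ and use \eqref{frame}. The converse follows from $|e^{n\Xi^t}v^t|\le e^{n\xi(v)}|v^t|$, and it gives the inequality everywhere.

\subsection{Reduction}

A \emph{test family} is a smooth family $\xi^*$ that equals $\chi_ju^j$ on finitely many disjoint disks in $\frac32\D$ and is zero elsewhere. Here $u^j$ is a constant filtration with rational exponents, defined over $\K_z$ throughout the $j$-th disk, and $0\le\chi_j\le1$ is taken from a fixed countable dense set of cut-off functions. There are countably many test families.

\begin{proposition}\label{prop:test}
Let $\xi^*$ be a test family, and let $h$ be the harmonic extension of $\tr\xi^*$ from $\partial\D$ to $\D$. For almost every $t$ the following holds: if $|s_n|\le1$ and $u\le\xi^*$ in $4\D$, then $\tr u\le h$ in $\frac12\D$.
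\end{proposition}

This implies Theorem~\ref{thm:local}. Indeed, let $4\D\subset\Omega$. We may assume that $|s_n|\le1$, so that $u\le0$. By (F1), $\tr u$ is upper semicontinuous. Let $\varphi>\tr u$ be continuous on $\partial\D$. Each $z\in\partial\D$ has a neighborhood in which $u\le u^z\le0$ and $\tr u^z<\varphi$, for some constant filtration $u^z$ over $\K_z$ with rational exponents. Cover all but a small part of the circle by disjoint disks, each inside one such neighborhood. This gives a test family with $u\le\xi^*\le0$, and with $\tr\xi^*<\varphi$ on $\partial\D$ outside a set of arbitrarily small length.

By the proposition, $\tr u$ is bounded in $\frac12\D$ by the Poisson integral of $\varphi$, and hence by that of $\tr u$. Approximating an arbitrary small circle by rational ones and using Fatou's lemma, we obtain the sub-mean inequality.

It remains to prove Proposition~\ref{prop:test}. We use a small parameter $\epsilon$, which runs over a sequence tending to zero. Constants denoted by $C$ do not depend on $\epsilon$, $t$, or $n$. Constants denoted by $c$, and the terms $o(\cdot)$ and $\mathcal O(\cdot)$ as $n\to\infty$, may depend on $\epsilon$ and $t$.

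\subsection{Comparison Function}

Choose finitely many points $b_l\in O$ with distinct, finite, non-critical projections, at least one in each component of $\RS$. Choose them so that each point of $E_i\cap2\overline\D$ is within $\epsilon$ of the projection of some $b_l$ on the $i$-th sheet. Join $b_l$ by a simple arc in $O$ to a point $b_l'$ whose projection lies outside $4\overline\D$ and differs from all $\pi(b_k)$.

There is a meromorphic differential that has a simple pole with residue $1/2\pi\mathrm i$ at $b_l$, has no other pole except $b_l'$, and has a single-valued integral $\ell_l$ off the arc. To get it, correct a differential of the third kind by one of the second kind with its pole at $b_l'$; the latter realize all periods. On the other components of $\RS$ put $\ell_l=0$. With distinct primes $\mathfrak p_l$, set
\[
\tau:=\exp\Big\{\sum\nolimits_l\ell_l\log\mathfrak p_l\Big\}.
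\]
This function is holomorphic near $\overline X$, so $\tau\in\mathcal H$. It continues along all paths on $\RS$ that avoid the points $b_l,b_l'$. A circuit around $b_l$ multiplies it by $\mathfrak p_l$, and any two branches differ by a rational factor.

Let $\mathcal B=\{\pi(b_l)\}$, and let $\tau_i$ be any branches of $\tau$ on the sheets $\z_i$ near a point of $4\D\setminus\mathcal B$. Given $i$, follow a path whose lift from $\z_i$ approaches some $b_l$, go around $\pi(b_l)$, and return. This multiplies $\tau_i$ by $\mathfrak p_l$ and fixes the other branches. Hence a polynomial relation among $\tau_1,\ldots,\tau_d$ would split into monomial ones, and these functions are algebraically independent. In particular, $\tau$ is free.

We identify $\K$ locally with the field generated by the $\tau_i$, using the original branch of $\tau$ on the sheets that lie in $X$. Different choices of branches differ by automorphisms that multiply the $T_i$ by rational numbers.

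\subsection{Dirichlet Problem}

Let $\Xi_*$ be the matrix $\Xi^\tau$ of the family $\xi^*$. A smooth positive definite matrix function on $\partial\D$ can be written as $Y^*Y$, with $Y^{\pm1}$ holomorphic in $\D$ and continuous in $\overline\D$ \cite{WM,GK}. Factor $e^{2n\Xi_*}=Y_n^*Y_n$. Then $|\det Y_n|=e^{nh}$. For $v\in\K^m$ with polynomial entries define
\[
w(v):=\Big(\limsup_n\frac1n\log|Y_nv^\tau|\Big)^*\quad\text{in }\D\setminus\mathcal B,
\]
and put $w:=\xi^*$ outside $\D$. The exponents of $w$ do not depend on the choice of branches.

\begin{lemma}\label{lem:dir}
In $\D\setminus\mathcal B$ the family $w$ is continuous, $\tr w=h$, and $\|w-\xi^*\|\le C(1-|z|)$.
\end{lemma}
\begin{proof}
Let $\lambda_i^*$ be the exponents of $\xi^*$, take $C\ge1+\max|\Delta\lambda_i^*|$, and put
\[
\Psi_n=\frac1n\log\big\|Y_ne^{-n\Xi_*}\big\|+C(|z|^2-1).
\]
This function vanishes on $\partial\D$. Let $z_0$ be a point of its maximum in $\overline\D$. By \eqref{frame}, in a neighborhood of $z_0$ of a fixed radius $c$, the function $\Psi_n-|z-z_0|^2$ differs by $\mathcal O(1/n)$ from the subharmonic function
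\[
\max_i\Big\{\frac1n\log|Y_n\Phi_i|-\lambda_i^*\Big\}+C(|z|^2-1)-|z-z_0|^2 .
\]
The maximum principle gives $\Psi_n(z_0)\le\max\{0,\Psi_n(z_0)-c^2\}+\mathcal O(1/n)$. Hence $\Psi_n\le\mathcal O(1/n)$, and so $w\le\xi^*+C(1-|z|^2)$.

By Proposition~\ref{prop:int}, $\tr w$ is subharmonic off $\mathcal B$. It is bounded above, so the last inequality and the maximum principle give $\tr w\le h$. Hadamard's inequality and (F1) give $\tr w\ge h$. Since $h$ is Lipschitz in $\overline\D$, the other claims follow from (F2) and Lemma~\ref{lem:cont}.
\end{proof}

Let $\sigma_j$ be the sum of the $j$ largest exponents of $w$, with $\sigma_0=0$. By Proposition~\ref{prop:int} and (F4), it extends subharmonically to $\D$. Fix a smooth subharmonic function $\beta$ with $\Delta\beta>0$ on $2\overline\D$ and $\beta=\log|z|$ for $|z|\ge3$. For a large integer $C$, put $\psi:=C(\beta+\log^+|z|)$. Then
\begin{equation}\label{psi}
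\sigma_j+\psi\ \text{ is subharmonic in }\C,\qquad 0\le j\le m.
\end{equation}
Indeed, by Lemma~\ref{lem:dir}, near $\partial\D$ this function dominates the subharmonic function $\sigma_j(\xi^*)+C\beta+C\log|z|$, with equality on $\partial\D$. The functions \eqref{psi} are bounded on $2\D$ independently of $\epsilon$. Therefore the Dirichlet integrals of the exponents of $w$ over $\D$ are at most $C$.

The next lemma shows that the branch points act like a natural boundary.

\begin{lemma}\label{lem:shield}
There are $r_0>0$ and $\delta(r)=C|\log r|^{-1/2}$, independent of $\epsilon$, with the following property. For $z_0\in\C$ and $\epsilon\le r\le r_0$ there is a constant filtration $w^0$, defined over $\K_z$ whenever $|z-z_0|<3r$, such that $\|w_z-w^0\|\le\delta(r)$ for these $z\notin\mathcal B$.
\end{lemma}
\begin{proof}
If $|z_0|\ge1-\sqrt r$, take $w^0=\xi^*_{z_0}$ and use Lemma~\ref{lem:dir}. Otherwise, the bound on the Dirichlet integrals and the Courant--Lebesgue lemma give a circle about $z_0$, of radius between $5r$ and $\sqrt r$ and missing $\mathcal B$, on which each exponent oscillates by at most $\delta'=C|\log r|^{-1/2}$. Take $z_1$ on this circle. Obtain $w^0$ from $w_{z_1}$ by dropping in (F5) the terms with $g_W\le2\delta'$.

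If $W$ is kept and $k=\dim W$, then $g_k>0$ on the whole circle. So $W$ returns to itself after continuation around the circle. In other words, the entries of its reduced echelon basis are invariant under the substitution $T_i\mapsto\varkappa_iT_i$, where $\varkappa_i$ is the product of the primes $\mathfrak p_l$ for which $b_l$ lies on the $i$-th sheet over the interior of the circle. The numbers $\varkappa_i\ne1$ are multiplicatively independent. The numerator and denominator of an invariant fraction in lowest terms are eigenvectors of the substitution with the same eigenvalue. Consequently, $W$ involves only those $T_i$ with $\varkappa_i=1$.

For such $i$, the branch $\tau_i$ is single-valued inside the circle, and $E_i$ misses the disk $|z-z_0|<3r$ by the choice of the points $b_l$. Take a splitting basis $\{v_i\}$ of $w^0$ over these indeterminates. The functions $w(v_i)$ are single-valued and subharmonic inside the circle, and $w(v_i)\le w^0(v_i)+2m\delta'$ on it. By the maximum principle, $w\le w^0+2m\delta'$ inside. Since $\tr w^0\le h(z_1)+C\delta'$ and $\tr w=h$, the claim follows from (F2).
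\end{proof}

\subsection{Smoothing}

Put $\delta=\delta(\epsilon)$, so that $\delta>\epsilon$ for small $\epsilon$.

\begin{lemma}\label{lem:smooth}
There are a smooth family $\xi$ with $\|\xi-w\|\le C\delta$ off $\mathcal B$, and a smooth subharmonic function $\phi_0$, such that $\phi_0+\lambda_i$ is subharmonic for each exponent $\lambda_i$ of $\xi$. Moreover, $\phi_0=M_0\log|z|$ for $|z|\ge4$, with an integer $M_0$ independent of $\epsilon$.
\end{lemma}
\begin{proof}
Let $g_k$ be the gaps between the exponents of $w$, and let $\chi$ be a radial mollifier of radius $\epsilon$. Put $\lambda_m=\sigma_1*\chi$ and $\tilde g_k=(g_k-4\delta)^+*\chi$.

Let $z_0\in\supp\tilde g_k$, and take $w^0$ from Lemma~\ref{lem:shield} with $r=\epsilon$. Then $w^0$ has a $k$-dimensional subspace $W(z_0)$ with gap larger than $2\delta$. So $W(z_0)$ is a sublevel subspace of $w_z$ for all $z\notin\mathcal B$ with $|z-z_0|<3\epsilon$. Thus it is locally constant on $\supp\tilde g_k$, takes finitely many values, and is defined over $\K_{z_0}$. For different $k$ these subspaces are nested. Splitting $\tilde g_k$ according to the value of $W(z_0)$ defines a smooth family $\xi$, and $\|\xi_{z_0}-w^0\|\le C\delta$ for every $z_0$.

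Finally, $g_k=\alpha_k-\beta_k$, where $\alpha_k=2(\sigma_{m-k}+\psi)$ and $\beta_k=\sigma_{m-k-1}+\sigma_{m-k+1}+2\psi$ are subharmonic by \eqref{psi}. Since $(g_k-4\delta)^+=\max\{\alpha_k-4\delta,\beta_k\}-\beta_k$, we can take
\[
\phi_0=\Big(\psi+\sum\nolimits_k\max\{\alpha_k-4\delta,\beta_k\}\Big)*\chi.\qedhere
\]
\end{proof}

From now on, $\Xi^t$ refers to this family $\xi$. Although $\xi$ was built from $\tau$, the matrix $\Xi^t$ makes sense for every free $t$. By \eqref{equiv} and the identity $|\det Y_n|=e^{nh}$, for large $n$ we have
\begin{equation}\label{Y}
\big\|(Y_ne^{-n\Xi^\tau})^{\pm1}\big\|\le e^{C\delta n},\qquad |z|\le1-\delta .
\end{equation}

\subsection{Gram Determinants}

Choose an integer $M_1$, independent of $\epsilon$, such that $M_1\log(4/3)-1$ exceeds the moduli of all exponents of $\xi^*$, $\xi$, and the filtrations $w^0$. Put
\[
M=M_0+M_1+1,\qquad \phi=\phi_0+(M_1+1)\log^+|z|*\chi .
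\]
Then $\phi=\phi_0$ for $|z|\le1-\epsilon$, and $\phi\ge\phi_0+(M_1+1)\log^+|z|$ everywhere. Let $\mathcal P_n$ be the space of rows of $m$ polynomials of degree at most $Mn$, and let $\mathsf a$ be the spherical area measure. For $s\in\mathcal P_n$ put
\[
|s|_t:=\big|se^{-n\Xi^t}\big|e^{-n\phi},\qquad \|s\|_t^2:=\int|s|_t^2\,\mathrm d\mathsf a .
\]
Let $\mathcal G_n(t)$ be the Gram determinant of the monomial basis in this norm. The next lemma follows the method of \cite{Ber,BB}.

\begin{lemma}\label{lem:gram}
If $t$ is free, then $\sup|s|_t\le c\sqrt n\,\|s\|_t$ and $\mathcal G_n(t)=e^{o(n^2)}\mathcal G_n(\tau)$.
\end{lemma}
\begin{proof}
Replace $\Xi^t$ by $\theta\Xi^t$, $0\le\theta\le1$. Define $k_i\ge0$ by $\Delta(\phi+\theta\lambda_i)=2\pi k_i\,\mathsf a$. On the disk $|z-z_0|<n^{-2/5}$, the function $n(\phi+\theta\lambda_i)$ is the sum of a harmonic function, a non-negative multiple of $|z-z_0|^2$, and $o(1)$. The sub-mean inequality on circles and \eqref{frame} give
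\[
\Big(|s\Phi_i|^2e^{-2n(\phi+\theta\lambda_i)}\Big)(z_0)\le\big(nk_i(z_0)+o(n)\big)\|s\|^2
\]
uniformly in $z_0$ and $\theta$. Near infinity one applies this to $z^{-Mn}s$ in the variable $1/z$. The first claim follows.

Let $B_i(z_0)$ be the sum of the left-hand sides over an orthonormal basis of $\mathcal P_n$. It equals their supremum over the unit ball, so $B_i\le nk_i+o(n)$. On the other hand, $\int\sum B_i\,\mathrm d\mathsf a=m(Mn+1)$ and $\int\sum k_i\,\mathrm d\mathsf a=mM$. Hence $B_i/n\to k_i$ in $L^1(\mathsf a)$, uniformly in $\theta$. Therefore
\[
\frac{\mathrm d}{\mathrm d\theta}\log\mathcal G_n=-2n\int\sum\lambda_iB_i\,\mathrm d\mathsf a=-2n^2\int\sum\lambda_ik_i\,\mathrm d\mathsf a+o(n^2).
\]
Neither the main term nor the value of $\mathcal G_n$ at $\theta=0$ depends on $t$.
\end{proof}

We now introduce a second norm, which depends polynomially on $t$ and does not see the interior of $\D$ except at finitely many points. For each $W$ in $\xi$, let $\Upsilon_W$ be its reduced echelon basis with the denominators cleared, written as a matrix of columns. Put
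\[
[s]_t^2:=e^{-2n\phi}\Big(|s|^2e^{-2n\lambda_m}+\sum_{W:\ z\in\supp g_W}\big|s\Upsilon_W^t\big|^2e^{-2n\lambda_{\dim W}}\Big).
\]
With $\operatorname{pr}_{W^t}$ in place of $\Upsilon_W^t$, this expression would lie between $|s|_t^2$ and $m|s|_t^2$. Let $\mathcal Z$ be the finite set of points at which some $\Upsilon_W^\tau$ drops rank on $\supp g_W$. Then
\begin{equation}\label{compare}
[s]_t\le c|s|_t,\qquad \min\{1,\dist(z,\mathcal Z)\}^c\,|s|_\tau\le c[s]_\tau .
\end{equation}

The measure $\Delta\phi_0/2\pi$ has bounded density and mass $M_0$. So we can choose sets $\mathcal N_n\subset5\D$ of $M_0n$ points whose counting measures, divided by $n$, converge to it. We can also arrange that the points are at least $(c\sqrt n)^{-1}$ apart and at least $1/n$ away from $\mathcal Z$. Let $\Pi_n$ be the monic polynomial with these zeros. Uniformly in $\C$,
\begin{equation}\label{Pi}
|\Pi_n(z)|=e^{n\phi_0(z)+o(n)}\min\{1,\dist(z,\mathcal N_n)\}.
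\end{equation}
Indeed, potentials with a truncated logarithmic kernel converge uniformly. By separation, the zeros within distance $r$ of $z$, other than the nearest one, contribute $\mathcal O(nr^2|\log r|)+o(n)$ to $\log|\Pi_n|$. Define
\[
(\|s\|_t')^2:=\int_{|z|>1-2\delta}[s]_t^2\,\mathrm d\mathsf a+\sum_{x\in\mathcal N_n}[s]_t^2(x),
\]
and let $\mathcal G_n'(t)$ be the corresponding Gram determinant. By \eqref{compare} and Lemma~\ref{lem:gram},
\begin{equation}\label{upper}
\|s\|_t'\le cn\|s\|_t .
\end{equation}

\begin{lemma}\label{lem:tau}
For large $n$ and all $s\in\mathcal P_n$, one has $\|s\|_\tau\le e^{C\delta n}\|s\|_\tau'$. Consequently, $\mathcal G_n'(\tau)\ge e^{-C\delta n^2}\mathcal G_n(\tau)$.
\end{lemma}
\begin{proof}
Let $\|s\|_\tau'=1$. By \eqref{compare}, $|s|_\tau\le n^c$ on $\mathcal N_n$. The same bound holds for $|z|\ge1-3\delta/2$. To see this, use \eqref{frame} and apply the sub-mean inequality to $s\Phi_i$ on those circles about $z$, of radius less than $1/n$, that stay at distance $(cn)^{-1}$ from $\mathcal Z$. Near infinity use the variable $1/z$.

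Put $y=sY_n^{-1}$. By \eqref{Y}, the quantities $|y|e^{-n\phi_0}$ and $|s|_\tau$ agree up to a factor $e^{\pm C\delta n}$ for $|z|\le1-\delta$. Choose a circle about the origin, of radius between $1-3\delta/2$ and $1-\delta$, at distance at least $n^{-2}$ from $\mathcal N_n$. Inside it, apply the maximum principle to the holomorphic row
\[
\frac{y(z)}{\Pi_n(z)}-\sum_x\frac{y(x)}{\Pi_n'(x)(z-x)},
\]
where $x$ runs over the enclosed points of $\mathcal N_n$. By \eqref{Pi}, this gives $|y|\le e^{n\phi_0+C\delta n}$ inside the circle. Thus $|s|_\tau\le e^{C\delta n}$ everywhere. The second claim follows since $\dim\mathcal P_n\le Cn$.
\end{proof}

\begin{lemma}\label{lem:prob}
For almost every $t$, one has $\mathcal G_n'(t)\ge e^{-o(n^2)}\mathcal G_n'(\tau)$.
\end{lemma}
\begin{proof}
The number $\|s\|_t'$ is the norm of the image of $s$ under a linear map into a fixed Hilbert space. This map is a polynomial of bounded degree in the restriction of $t$ to a compact set $K\subset X$. Taking the top exterior power, we get $\mathcal G_n'(t)=\|\mathcal Q_n(t)\|^2$, where $\mathcal Q_n$ is a vector-valued holomorphic polynomial of degree at most $cn$. On bounded subsets of $C(K)$, its norm and its Lipschitz constant are at most $e^{cn^2}$. Lemma~\ref{lem:tau} shows that $\mathcal G_n'(\tau)\ge e^{-cn^2}$.

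In both the real and the complex case, $t$ is the standard Gaussian series of a real Hilbert space $\mathcal H_0\subseteq\mathcal H$ with $\mathcal H_0+\mathrm i\mathcal H_0=\mathcal H$. Its law does not depend on the orthonormal basis of $\mathcal H_0$. Cover $K$ by finitely many coordinate disks whose doubles are relatively compact in $X$, and choose a basis adapted to the orders of vanishing at their centers. Discard the elements that vanish on $K$. By Schwarz's lemma we may then assume that, on $K$,
\[
t=\sum\zeta_kt_k,\qquad \tau=\sum a_kt_k,\qquad |t_k|\le ce^{-k/c},
\]
with real Gaussian $\zeta_k$ and bounded complex $a_k$. Let $\hat t,\hat\tau$ be the sums of the first $n^3$ terms. Almost surely, for large $n$, these truncations change $\mathcal Q_n$ by at most $e^{-n^3/c}$, which is negligible.

Expand $\mathcal Q_n(\hat t)$ in orthonormal products of Hermite polynomials of the $\zeta_k$. There are $e^{\mathcal O(n\log n)}$ terms, and each product is at most $e^{\mathcal O(n\log n)}$ at the point $(a_k)$. By the Cauchy--Schwarz inequality,
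\[
\mathcal G_n'(\hat\tau)\le e^{\mathcal O(n\log n)}\,\mathbb E\,\mathcal G_n'(\hat t).
\]
The Carbery--Wright inequality \cite[Theorem~8]{CW} states that a polynomial $P$ of degree at most $k$, in any number of standard Gaussian variables, satisfies $\mathbb P\{|P|\le\alpha\,\mathbb E|P|\}\le Ck\alpha^{1/k}$. Apply it to $P=\mathcal G_n'(\hat t)$ with $\alpha=\exp\{-n^{3/2}\}$. The resulting probabilities are summable, and the Borel--Cantelli lemma finishes the proof.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:test}}

By Lemmas~\ref{lem:gram}--\ref{lem:prob}, for almost every $t$ and all large $n$,
\[
\mathcal G_n'(t)\ge e^{-C\delta n^2}\mathcal G_n(t).
\]
The ratio of these determinants is the product of the squared singular values of the identity map from $(\mathcal P_n,\|\cdot\|_t)$ to $(\mathcal P_n,\|\cdot\|_t')$. By \eqref{upper}, each singular value is at most $cn$. Put $\eta=\delta^{1/3}$. If $\epsilon$ is small and $n$ is large, then fewer than $\eta n$ singular values are below $e^{-\eta n}$. Hence every subspace of dimension at least $\eta n$ contains some $s\ne0$ with
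\begin{equation}\label{good}
\|s\|_t\le e^{\eta n}\|s\|_t' .
\end{equation}

Let $s_n$ be as in the proposition. We treat its rows one at a time. Let $\hat s_n$ be the Taylor polynomial of degree $M_1n$ of a row. It differs from the row by at most $4(3/4)^{M_1n}$ in $3\D$, which is negligible by the choice of $M_1$. We may thus assume that $\hat s_n\not\equiv0$. Also $|\hat s_n|\le2|z|^{M_1n}$ for $|z|\ge1$. For $1-3\delta<|z|<3$ we have $u\le\xi^*\le\xi+C\delta$. So \eqref{equiv} gives, for large $n$,
\[
\big|\hat s_ne^{-n\Xi^t}\big|\le e^{C\delta n}\max\{1,|z|\}^{M_1n},\qquad |z|\ge1-2\delta .
\]

Apply \eqref{good} to the subspace $\{q\,\Pi_n\hat s_n:\deg q\le\eta n\}$ of $\mathcal P_n$. Normalize the resulting polynomial $q_n$ by $\max_{\overline\D}|q_n|=1$. The row $q_n\Pi_n\hat s_n$ vanishes on $\mathcal N_n$, so $\|q_n\Pi_n\hat s_n\|_t'\le e^{C\delta n}$. By \eqref{good} and Lemma~\ref{lem:gram},
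\begin{equation}\label{inside}
\big|q_n\Pi_n\hat s_ne^{-n\Xi^t}\big|\le e^{n\phi_0+C\eta n},\qquad |z|\le3/4 .
\end{equation}

Fix $z_0\in\frac12\D$. Take $w^0$ from Lemma~\ref{lem:shield} with $r=\eta$, and a splitting basis $\{v_i\}$ with polynomial entries in the indeterminates that $w^0$ involves. In the disk $|z-z_0|\le2\eta$ we have $\xi(v_i)\le w^0(v_i)+C\delta(\eta)$. Therefore \eqref{inside} yields there
\[
\frac1n\log|\hat s_nv_i^t|\le w^0(v_i)+C\delta(\eta)-\frac1n\log|q_n|+\phi_0-\frac1n\log|\Pi_n|+o(1).
\]
The left-hand side is subharmonic. Average it over disks of radius $\eta$ with centers near $z_0$. By \eqref{Pi}, the mean of $\phi_0-\frac1n\log|\Pi_n|$ tends to zero. Factoring $q_n$, we see that the mean of $-\frac1n\log|q_n|$ is at most $C\eta|\log\eta|$. Consequently $u_{z_0}(v_i)\le w^0(v_i)+C\delta(\eta)$, and by (F1),
\[
\tr u_{z_0}\le h(z_0)+C\delta(\eta).
\]
Letting $\epsilon\to0$ completes the proof of Proposition~\ref{prop:test} and of Theorem~\ref{thm:local}.\qed

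\section{Global Analysis}\label{sec:global}

\subsection{Irreducibility}

\begin{lemma}\label{lem:irr}
There is no locally constant family of non-zero subspaces $Z_z\subseteq V_z$, $z\in\C\setminus\Sigma$, such that $Z_z\subseteq\langle e_1,\ldots,e_p\rangle$ for large $z$.
\end{lemma}
\begin{proof}
Suppose there is one. Then $e_0\notin Z_z$ for all $z$. By \eqref{jump}, the image $\bar Z_z$ of $Z_z$ in $V_z/\langle e_0\rangle=\K_z^p$ is locally constant in the standard coordinates. The set of points $\z$ for which $\bar Z_{\pi(\z)}$ involves $T_\z$ is open and closed in $\pi^{-1}(\C\setminus\Sigma)$, and it misses $O$. So it is empty, and $\bar Z$ is a fixed subspace defined over $\Bbbk$.

Take a non-zero $(a_j)\in\bar Z\cap\Bbbk^p$. For $z\notin F\cup\Sigma$ there is a unique $b_z\in\K_z$ with $\sum a_je_j-b_ze_0\in Z_z$. The element $b$ is locally constant off $F$ and vanishes for large $z$. Across $F$ it jumps by $\sum\pm a_j\mathsf r_j$, summed over those $F_j$ that are crossed. Hence $b$ is a polynomial everywhere.

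The property ``$b_{\pi(\z)}$ involves $T_\z$'' is locally constant in $\pi^{-1}(\C\setminus\Sigma)$ away from the lifts $\z_{jl}(F_j)$, which form a compact subset of $X$. It fails on $O$, and so it fails in a neighborhood of $\overline O$. Thus $b^t$ is bounded for every $t$ holomorphic on $X$. The function $\sum a_jf_j-b^t$ has no jump, is locally square integrable, and vanishes at infinity. It is therefore zero, which contradicts Condition~\ref{cond}.
\end{proof}

\subsection{Asymptotics of Hermite-Pad\'e Approximants}

Fix a free $t$ for which Theorem~\ref{thm:local} holds. Take any subsequence of the given multi-indices along which $n=|\vec n|$ strictly increases. Define $u(v)$ as the regularized upper limit of $\frac1n\log|\mathcal R_{\vec n}[v]|$ for type II, and of $\frac1n\log|\mathcal L_{\vec n}[v]|$ for type I, after clearing denominators. Locally, $u$ has the form \eqref{u}. Near $F$ one continues the remainders analytically from one side.

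The Bernstein--Walsh inequality and Cauchy's formula bound the exponents of $u$ from above on bounded sets. Together with \eqref{II}, \eqref{I}, and Schwarz's lemma, they give for large $z$ and $j\ge1$
\begin{equation}\label{growth}
\begin{aligned}
u(e_0)&\le\log|z|+C,&u(e_j)&\le-c_j\log|z|+C&&\text{(type II)},\\
u(e_0^\vee)&\le-\log|z|+C,&u(e_j^\vee)&\le c_j\log|z|+C&&\text{(type I)}.
\end{aligned}
\end{equation}
By Hartogs' lemma and the normalization, the function $u(e_0)$, respectively $\max_{j\ge1}u(e_j^\vee)$, has maximum zero on the unit circle.

By Theorem~\ref{thm:local}, $\tr u$ is subharmonic in $\C\setminus\Sigma$. By \eqref{growth} and (F1) it is bounded above, so it is constant. If $\Upsilon$ is a polynomial basis of a subspace $W$, then Theorem~\ref{thm:local} applied to $s_n\Upsilon^t$ shows that $\tr(u|W)$ is subharmonic as well.

\emph{The constant $\tr u$ is finite.} Suppose not. Let $Z_z$ be the space of vectors $v$ with $u(v)\equiv-\infty$ near $z$. Since the fields are countable, for almost every $z$ the filtration $u_z$ is finite off $Z_z$. In particular, $Z_z\ne0$ almost everywhere.

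Choose integers $k_n\uparrow\infty$ so slowly that, for each $v\in Z_z$ with polynomial entries, $|s_nv^t|\le e^{-k_nn}$ near $z$ for large $n$. Append to $s_n$ the rows of $e^{-k_nn}I$, and give the resulting matrix the index $k_nn$. The family \eqref{u} of these matrices equals $-1$ on $Z_z\setminus\{0\}$ and $0$ off $Z_z$. By Theorem~\ref{thm:local}, the bounded function $-\dim Z_z$ is subharmonic in $\C\setminus\Sigma$, hence constant. So $Z$ is a locally constant family of non-zero subspaces. They are proper by the normalization.

For type II, suppose that $Z_z\not\subseteq\langle e_1,\ldots,e_p\rangle$ for large $z$. Then $u(e_0)\le\max_{j\ge1}u(e_j)\to-\infty$ at infinity, which is impossible for a subharmonic function $u(e_0)\not\equiv-\infty$. So $Z$ contradicts Lemma~\ref{lem:irr}.

For type I, consider the filtration induced on $V_z^\vee/Z_z$. Its trace equals $\tr(u|W)$ for any local complement $W$ of $Z$, so it is subharmonic, and it is finite almost everywhere. Suppose that $e_0^\vee\notin Z_z$ for large $z$. Then $e_0^\vee$ and fewer than $p$ of the other $e_j^\vee$ form a basis of the quotient. By \eqref{growth} the trace tends to $-\infty$ at infinity, which is again impossible. So $e_0^\vee\in Z_z$ for large $z$, and the annihilator of $Z$ contradicts Lemma~\ref{lem:irr}.

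\emph{Identification of the limit.} By Lemma~\ref{lem:cont}, the family $u^\circ=u-\frac1m\tr u$ is continuous. For type II it satisfies (a)--(c). This proves the existence part of Theorem~\ref{thm:FB}, and $u^\circ=\xi$ by uniqueness.

For type I, consider the dual of $u^\circ$. Its trace on a subspace $W$ equals the trace of $u^\circ$ on the annihilator of $W$, so it satisfies (a). It satisfies (b) and (c) by \eqref{growth} and (F2). Hence $u^\circ=\xi^\vee$.

The normalization on the unit circle now gives $u=\xi-\kappa$ and $u=\xi^\vee-\kappa'$, respectively. So the regularized upper limit is the same along every subsequence. A sequence of subharmonic functions that is locally bounded above and does not tend to $-\infty$ has a subsequence converging in $L^1_{\rm loc}$, and the limit is its regularized upper limit. This proves \eqref{main}.

Statements (i)--(iii) follow by taking $v=e_0$, $v'=e_j^\vee$, and $v=e_j$. The masses are as claimed because, by (F2), the inequalities in (c) and their duals are equalities up to $\mathcal O(1)$. Finally, for large $z$ the hyperplane $\langle e_1,\ldots,e_p\rangle$ is a sublevel subspace, so $\xi(e_0)=-\tr(\xi|\langle e_1,\ldots,e_p\rangle)$. By (a) this function is harmonic there, and $\mu$ has compact support. This completes the proof of Theorem~\ref{thm:main}.\qed

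\end{document}
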